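\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rev}{Rev}
\DeclareMathOperator{\Opt}{Opt}

\title[Samples for exactly truthful auctions]{Exactly truthful auctions cannot be learned from polynomially many samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study revenue maximization from samples for additive bidders with independent values in $[0,1]$. Gonczarowski and Weinberg showed that polynomially many samples suffice to learn a nearly optimal auction in which truthful bidding is approximately a dominant strategy, and left open whether the word ``approximately'' can be removed. We show that it cannot: with $m$ bidders and $m$ items, $\exp(m^{\Omega(1)})$ samples are needed. The proof attaches to each nearly optimal auction a pair of subsidy functions which control it on a set of exponentially small probability. Two examples indicate the scope of the result.
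\end{abstract}
\maketitle

\section{Introduction}

A seller offers $m$ items to $n$ additive bidders. The \emph{type} of bidder $i$ is the vector $v_i\in[0,1]^m$ of his values. A \emph{mechanism} $M=(x,p)$ is a Borel map which assigns to each profile $v=(v_1,\dots,v_n)$ winning probabilities $x_i(v)\in[0,1]^m$ and expected payments $p_i(v)\in\R$, subject to the \emph{supply constraint}
\begin{equation}\label{Supply}
z_j(v):=\sum_i x_{ij}(v)\le 1\quad\text{for every item } j.
\end{equation}
Write $u_i(v)=v_i\cdot x_i(v)-p_i(v)$. We call $M$ \emph{truthful} if it is individually rational and dominant-strategy incentive compatible, that is, if $u_i\ge0$ and
\begin{equation}\label{IC}
u_i(v)\ge v_i\cdot x_i(v_i',v_{-i})-p_i(v_i',v_{-i})\quad\text{for all } i,\ v,\ v_i'.
\end{equation}
For a distribution $D$ of profiles let $\Rev(M,D)=\E_D\sum_ip_i$, and let $\Opt(D)$ be the supremum of $\Rev(M,D)$ over all truthful $M$. We speak of a \emph{product distribution} if all $nm$ values are independent. A \emph{learner} is a possibly randomized procedure which receives independent samples from $D$ and returns a truthful mechanism. Its running time is unrestricted.

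How many samples are needed to come within $\eta$ of $\Opt(D)$ for every product distribution? For one item a polynomial number suffices, see \cite{CR14,GHZ19}. For several items, truthful auctions which earn a constant fraction of the optimum can be learned (\cite{MR16,CD17}). Gonczarowski and Weinberg proved that a number polynomial in $n,m,1/\eta$ suffices if the output may violate (\ref{IC}) by an inverse polynomial amount (\cite[Theorem 11]{GW21}; see also \cite{BCD20}). They obtained exact truthfulness for one bidder and for one item. Whether their theorem holds with exact truthfulness in general was left open; see the discussion after \cite[Open Problem 2]{GW21}. The exponential lower bound of Dughmi, Han and Nisan \cite{DHN14} does not decide this, since it depends on correlation between the items.

Our main result answers the question in the negative.

\begin{theorem}\label{Main}
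There is a constant $c_0>0$ such that the following holds for all sufficiently large $m$ and $n=m$. For every learner which uses at most $\exp(m^{c_0})$ samples there is a finitely supported product distribution $D$ such that, with probability at least $0.99$, its output $M$ satisfies
\[
\Rev(M,D)<\Opt(D)-1.
\]
\end{theorem}

To our knowledge this is the first superpolynomial lower bound for the problem with independent values. The numbers of bidders and items both grow in our construction. We do not determine the dependence on $\eta$ when they are fixed.

\subsection{One unknown marginal}

Theorem \ref{Main} will be deduced from a more precise statement, in which the seller is told all marginals but one.

\begin{theorem}\label{OneMarginal}
There is an integer $C_0$ such that for all sufficiently large $L$ there are $n,m\le L^{C_0}$ and product distributions $D^h$, indexed by the functions $h:\{0,1\}^L\to\{0,1\}$, with the following properties.
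\begin{enumerate}
\item Only one of the $nm$ marginals depends on $h$.
\item Each marginal is supported on at most $6\cdot2^L$ points. Distinct values which a given coordinate can take, for any choices of $h$, are at least $5^{-L}L^{-C_0}$ apart.
\item If $h$ is uniformly random and $M$ is returned by a learner which receives at most $2^{L-1}$ samples from $D^h$, then
\[
\PP\big(\Rev(M,D^h)\ge\Opt(D^h)-L^{-C_0}\big)\le\exp(-2^L/16).
\]
\end{enumerate}
\end{theorem}

The number $2^{L-1}$ is sharp for this family up to a factor polynomial in $L$ (see Example \ref{SmallSupport}).

\subsection{Finite type spaces}

A mechanism may also be defined only on a product of finite sets of types, and truthfulness then refers to these types. The following familiar observation lets us pass back to the cube.

\begin{lemma}\label{Extension}
A truthful mechanism on a product of finite subsets of $[0,1]^m$ extends to a truthful mechanism on all profiles.
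\end{lemma}

\begin{proof}
If the reports of the other bidders lie in the given sets, offer bidder $i$ the empty outcome at price $0$ and all outcomes, with their prices, which his given types receive. The given types keep their outcomes and other types take a best one. In all other cases offer him nothing. At a new profile at most one bidder is served, so (\ref{Supply}) holds.
\end{proof}

\subsection{Approximate truthfulness}

Call a mechanism \emph{$\zeta$-truthful} if $u_i\ge0$ and (\ref{IC}) holds up to an additive error $\zeta$. Theorem \ref{OneMarginal} implies that no bound of the form $\mathrm{poly}(n,m,1/\eta)\,\zeta^{-o(1)}$ is valid for learning such mechanisms.

\begin{corollary}
Let $\zeta=32^{-L}$. For large $L$, part (3) of Theorem \ref{OneMarginal} remains true for procedures which return $\zeta$-truthful mechanisms, if $L^{-C_0}$ is replaced by $L^{-C_0}/2$. Thus more than $\frac12\zeta^{-1/5}$ samples are needed.
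\end{corollary}

\begin{proof}
We use the standard device of mixing with a strictly truthful mechanism (cf.\ \cite{FKKV13}). With probability $\gamma=L^{-C_0}/(2m)$ replace the output by $x_i=v_i/n$, $p_i=\|v_i\|_2^2/(2n)$. The revenue falls by at most $\gamma m$. The new part of the mixture makes a false report $v_i'$ cost $\gamma\|v_i-v_i'\|_2^2/(2n)$. By part (2), this exceeds $\zeta$ for any two distinct types which occur in the family. So the mixture is truthful on these types. Extend it by Lemma \ref{Extension} and apply Theorem \ref{OneMarginal}.
\end{proof}

\subsection{Subsidies}

The term ``subsidy'' comes from the work of Beiglb\"ock and Schachermayer on optimal transport \cite{BS11}. They attach to a non-optimal transport plan a nonnegative \emph{subsidy function}. Its integral is the optimality gap, and once it is added the cyclical monotonicity inequalities hold at \emph{all} points, including those which the plan does not see. The link between such inequalities and incentive constraints is due to Rochet \cite{Ro87}.

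We use no theorem of \cite{BS11}, but our argument resembles this scheme. From a nearly optimal auction we construct subsidies $\phi,\psi$, each a function of the type of one bidder, which have small integrals. With their help certain inequalities hold at every point of a set of profiles on which the revenue alone gives no control. Adding these inequalities along a path, in the spirit of \cite[Example 4.2]{BS11}, shows that the auction determines most values of $h$.

\subsection{Conventions}

Throughout, $L$ is large and
\[
K=2L+4,\qquad \eps=L^{-\alpha},\qquad \omega=\eps^{17}.
\]
We write $U\lesssim W$ if $U\le L^CW$, and $U=O^*(W)$ if $|U|\lesssim W$. Here $C$ is an absolute constant which does not depend on $\alpha$. Only finitely many such constants occur, and $\alpha$ is a fixed integer which is large compared with all of them. In particular $U\lesssim\eps W$ implies $U\le W/100$.

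In the auxiliary markets of Sections \ref{SecSubsidy} and \ref{SecClauses}, values may be negative and each bidder is \emph{eligible} only for a specified set of items. Both features disappear in Proposition \ref{Removal}. Unit vectors are denoted by $e_j$. A mechanism is \emph{deterministic} if all $x_{ij}$ take values in $\{0,1\}$.

A \emph{literal} is an expression $z_j$ or $1-z_j$, and a \emph{clause} is a finite set of literals. The \emph{deficit} of a clause $\Gamma$ is $(1-\sum_{l\in\Gamma}l)_+$. We regard the conditions $z_j=0$, $z_j\le z_{j'}$ and $z_j+z_{j'}\ge1$ as the clauses $\{1-z_j\}$, $\{1-z_j,z_{j'}\}$ and $\{z_j,z_{j'}\}$. The condition $z_j=z_{j'}$ is a pair of clauses.

\section{Monotonicity with subsidies}\label{SecSubsidy}

Adding two instances of (\ref{IC}) gives the inequality for cycles of length two,
\begin{equation}\label{Mon}
(v_i'-v_i)\cdot\big(x_i(v_i',v_{-i})-x_i(v_i,v_{-i})\big)\ge0 .
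\end{equation}
An allocation which satisfies (\ref{Supply}) and (\ref{Mon}) will be called \emph{monotone}. For every vector $d$ it satisfies
\begin{equation}\label{Probe}
d\cdot x_i(v_i,v_{-i})\le d\cdot x_i(v_i',v_{-i})+\|v_i'-v_i-d\|_1 .
\end{equation}

Here is an informal picture of this section. The possible values of a bidder $A$ for one item are stones in a river. The type of a bidder $B$ contains an address, which prescribes a sequence of jumps. We impose rules under which the statement ``$A$ does not win'' is passed on from stone to stone along the jumps. The rules make it true on the left bank and false on the right bank, so they can be obeyed only if the river cannot be crossed. For each of the $2^L$ addresses one of two stones in midstream is missing. A seller who does not know which one has to provide for both, and then the crossing is complete.

\subsection{Stepping stones}

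Let $\Theta=\{0,1\}^L$ be the set of \emph{addresses} and put $\lambda_\ell=5^{-\ell}\eps$. An address $\theta$ determines nested intervals $[l_\ell,r_\ell]$ of length $\lambda_\ell$, $0\le\ell\le L$. The first is $[\eps,2\eps]$, and $[l_\ell,r_\ell]$ is the second fifth of its predecessor if $\theta_\ell=0$ and the fourth fifth if $\theta_\ell=1$. Set
\[
\big(w_0(\theta),\dots,w_K(\theta)\big)=\big(0,\ l_0,\dots,l_L,\ l_L+\tfrac13\lambda_L,\ l_L+\tfrac23\lambda_L,\ r_L,\dots,r_0\big).
\]
Let $W$ be the set of all these \emph{stones}, for all $\theta$. For $h:\Theta\to\{0,1\}$, let $W_h$ be obtained from $W$ by deleting $w_{L+3-h(\theta)}(\theta)$ for each $\theta$. Thus $w_{L+2+h(\theta)}(\theta)$ is kept.

The steps $d_c(\theta)=w_c(\theta)-w_{c-1}(\theta)$ are
\begin{gather*}
d_1=\eps,\qquad d_{L+2}=d_{L+3}=d_{L+4}=\lambda_L/3,\\
d_{1+\ell}=(1+2\theta_\ell)\lambda_\ell,\qquad d_{K+1-\ell}=(3-2\theta_\ell)\lambda_\ell\qquad(1\le\ell\le L).
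\end{gather*}
An endpoint of level $\ell$ has distance at least $\lambda_\ell/5$ from all other stones, and the steps adjacent to it are at most $3\lambda_\ell$. Checking also $w_0,w_{L+2},w_{L+3}$, we find
\begin{equation}\label{Isolation}
|w-w_c(\theta)|\ge\tfrac1{15}\max\{d_c(\theta),d_{c+1}(\theta)\}\quad\text{for } w\in W\setminus\{w_c(\theta)\},
\end{equation}
where $d_0=d_{K+1}=0$. In particular $d_{c+1}\le15d_c$ for $c\geq1$.

For each $1\le c\le K$ fix $\ell(c)\in\{1,\dots,L\}$ such that $d_c(\theta)$ depends only on $\theta_{\ell(c)}$. We introduce $2K$ \emph{jump items} $(c,0),(c,1)$, and put
\[
i(c,\theta)=(c,\theta_{\ell(c)}),\qquad \tau_{i(c,\theta)}=\tfrac{21}{20}\,d_c(\theta).
\]

\begin{lemma}\label{Thresholds}
For all $h$ and $\theta$ there are $T_1(\theta),\dots,T_K(\theta)\in[0,3\eps]$ such that $T_1(\theta)=\tau_{i(1,\theta)}$, $T_K(\theta)<2\eps$, and for $w\in W_h$ and $1\le c<K$
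\[
w+\tau_{i(c+1,\theta)}>T_{c+1}(\theta)\quad\Longrightarrow\quad w>T_c(\theta).
\]
\end{lemma}

\begin{proof}
We suppress $\theta$. Put $q_0=0$ and $T_c=q_{c-1}+\tau_{i(c)}$, and let $q_c$ be the largest element of $W_h$ not exceeding $T_c$. The implication follows from this definition.

If $q_{c-1}\le w_{c-1}$, then $T_c\le w_c+d_c/20$, so $q_c\le w_c$ by (\ref{Isolation}). Hence $q_c\le w_c$ and $T_c\le3\eps$ for all $c$. If $q_{c-1}<w_{c-1}$, then $q_{c-1}\le w_{c-1}-d_c/15$, so $q_c\le T_c<w_c$. The inequality $q_c\le w_c$ is strict at the deleted stone, and therefore from there on. Thus $T_K<w_K=2\eps$.
\end{proof}

\subsection{Two bidders and six rules}

Bidders $A$ and $B$ are both eligible for two items $a$ and $b$. In addition $A$ is eligible for the jump items and for an \emph{escape item} $*$, and $B$ is eligible for \emph{address items} $1,\dots,L$. We call all of these the \emph{basic items}.

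The type $y$ of $A$ has the following independent coordinates.
\begin{itemize}
\item $y_a$ equals each of $0,\eps,2\eps$ with probability $1/4$, and $1$ with probability $\eps^2$. For each $c\in\{2,\dots,K-1\}\setminus\{L+2,L+3\}$ it equals, with probability $\eps$, the stone $w_c(\theta)$ of a uniformly random address $\theta$. With probability $\eps$ it equals $w_{L+2+h(\theta)}(\theta)$ for a uniformly random $\theta$. Otherwise it equals $-1$.
\item $y_b$ equals each of $-4,-2$ with probability $\eps^3$, and $-3$ otherwise.
\item For a jump item $i$, $y_i$ equals each of $-1,\tau_i,1$ with probability $\eps$, and $0$ otherwise.
\item $y_*=-\eps^{-3}$.
\end{itemize}
The type $t$ of $B$ has the following independent coordinates.
\begin{itemize}
\item $t_b$ equals $(K-c)\eps$ with probability $1/(2K)$ for each $c=1,\dots,K$; we then say that $B$ is in \emph{state} $c$. It equals $1$ with probability $\eps^2$, and $-1$ otherwise.
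\item $t_a$ is distributed like $y_b$.
\item $t_\ell=2K\eps\,\theta_\ell$ for $1\le\ell\le L$, where the \emph{address} $\theta$ of $B$ is uniform on $\Theta$.
\end{itemize}
Denote the two laws by $\mu_h$ and $\nu$, and expectation under $\mu_h\otimes\nu$ by $\E_h$. Let $\mathcal Y$ be the union of the supports of all $\mu_h$, and $\mathcal T$ the support of $\nu$.

Call $y$ \emph{regular} if $0\le y_a<1$ and $0\le y_i<1$ for all jump items $i$. Call $t$ \emph{regular} if $|t_b|\neq1$. The rules are as follows, where $\theta$ is the address of $B$.
\begin{enumerate}
\item[(R1)] If $|y_a|=1$ and $|t_b|=1$, then $z_a=0$ and $z_b=0$.
\item[(R2)] If $|y_a|=1$ and $B$ is in state $c$, then $z_a+z_b\ge1$ and $z_a=z_{i(c,\theta)}$.
\item[(R3)] If $B$ is in state $c$, then $z_{(c',0)}=0$ and $z_{(c',1)}=0$ for all $c'\ne c$.
\item[(R4)] If $y$ is regular and $t_b=-1$, then $z_a+z_b\ge1$.
\item[(R5)] If $y$ is regular, $y_a=0$ and $B$ is in state $1$, then $z_{i(1,\theta)}\le z_*$.
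\item[(R6)] If $y$ is regular, $y_a=2\eps$ and $B$ is in state $K$, then $z_{i(K,\theta)}+z_*\ge1$.
\end{enumerate}
Splitting according to the signs, the state $c$ and the bit $\theta_{\ell(c)}$, we view this as a list of $O^*(1)$ implications, each with a single clause as its conclusion. For an allocation $X=(x^A,x^B)$, let $f(y,t)$ be the sum of the deficits of those conclusions whose premise holds at $(y,t)$.

A seller who knows $h$ can obey the rules.

\begin{proposition}\label{Reference}
For each $h$ there is a deterministic truthful mechanism on the support of $\mu_h\otimes\nu$ which has $f=0$ and expected revenue at least $-12$.
\end{proposition}

\begin{proof}
Put $s=y_b+t_a+6$, which is an integer. If $s\ne0$, then $A$ receives the escape item at the price $y_*$. This does not affect his incentives, and it lowers the expected revenue by at most $4$.

If $t$ is not regular, $A$ receives nothing else. If $B$ is in state $c$ with address $\theta$, then $A$ chooses between $\{a,i(c,\theta)\}$ at the price $T_c(\theta)+t_a+2$ and $\{b\}$ at the price $-4$. He takes the first option exactly when
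\begin{equation}\label{ChoiceA}
y_a+y_{i(c,\theta)}-T_c(\theta)>s .
\end{equation}

Bidder $B$ receives each address item $\ell$ with $\theta_\ell=1$ at the price $K\eps$. If $y$ is not regular, he receives nothing else. Suppose that $y$ is regular. By Lemma \ref{Thresholds}, the indices $c$ with $y_a+y_{i(c,\theta)}>T_c(\theta)$ form an initial segment $\{1,\dots,c^*\}$, where $0\le c^*\le K$. Put $T'(y,\theta)=(K-c^*-\frac12)\eps$. Now $B$ chooses between $\{b\}$ at the price $T'(y,\theta)+y_b+2$ and $\{a\}$ at the price $-4$. He takes the first option exactly when
\begin{equation}\label{ChoiceB}
t_b-T'(y,\theta)>s .
\end{equation}
A false address costs $B$ at least $K\eps$ on the address items and changes $T'$ by at most $K\eps$. So (\ref{IC}) holds for both bidders. The second options have nonnegative utility, which gives individual rationality.

If $y$ and $t$ are both regular, the left sides of (\ref{ChoiceA}) and (\ref{ChoiceB}) lie in $(-1,1)$, and one is positive if and only if the other is. Hence the two conditions agree and (\ref{Supply}) holds. In all other cases at most one bidder receives $a$ or $b$. Rules (R1)--(R4) hold by construction. Rules (R5) and (R6) follow from $z_*=1$ if $s\ne0$, and from the properties of $T_1$ and $T_K$ if $s=0$. Apart from the escape item, each bidder pays at least $-4$.
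\end{proof}

\subsection{Construction of the subsidies}

\begin{definition}
A monotone allocation on $\mathcal Y\times\mathcal T$ is \emph{good for $h$} if $\E_hf\le\eps^{13}$ and $\E_hz_*\le\eps^2$.
\end{definition}

The aim of this subsection is to show that such an allocation nearly determines $h$.

\begin{proposition}\label{Decoding}
To each monotone allocation $X$ on $\mathcal Y\times\mathcal T$ one can assign a function $g_X:\Theta\to\{0,1\}$ such that $g_X$ differs from $h$ at no more than $2^{L-3}$ addresses whenever $X$ is good for $h$.
\end{proposition}

Fix $X$. Let $y^\circ$ be the type with $y_a=0$, $y_b=-3$ and $y_i=0$ for all jump items. The set $\mathcal P\subseteq\mathcal Y$ of \emph{probes} consists of the types $y^\circ+d$ with $d$ of the form $\pm(e_a+e_b)$, $\pm(e_a-e_i)$ or $e_i$, where $i$ is a jump item. The \emph{path types} are
\[
y^c(\theta)=y^\circ+w_c(\theta)e_a+\tau_{i(c+1,\theta)}e_{i(c+1,\theta)}\qquad(0\le c\le K),
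\]
where the last term is omitted for $c=K$. They are regular, and their $\ell^1$-distance from $y^\circ$ is at most $4\eps$.

Let $t^c(\theta)$ be the type of $B$ in state $c$ with $t_a=-3$ and address $\theta$. Let $t^\pm(\theta)$ be the types with $t_b=\pm1$, $t_a=-3\pm1$ and address $\theta$. With $\eps_1=(2L+2)K\eps$ we define the subsidies
\begin{align*}
\phi(y)&=\eps_1+2^{-L}\sum_{\theta'\in\Theta}\Big[f\big(y,t^-(\theta')\big)+f\big(y^\circ+e_a+e_b,t^-(\theta')\big)\Big],\\
\psi\big(t^c(\theta)\big)&=\eps_1+\sum_{y'\in\mathcal P}\Big[f\big(y',t^c(\theta)\big)+f\big(y',t^+(\theta)\big)\Big].
\end{align*}
They do not depend on $h$. The next lemma holds at every pair under consideration, however small its probability.

\begin{lemma}\label{Sandwich}
Let $y$ be any path type and $t=t^c(\theta)$. At the profile $(y,t)$ we have
\begin{gather}
|x^A_a-x^A_{i(c,\theta)}|\le\psi(t),\qquad x^A_{i(c',\theta)}\le\psi(t)\quad(c'\neq c),\label{Pin}\\
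x^A_a-\phi(y)\le x^B_b\le x^A_a+\psi(t).\label{Sand}
\end{gather}
\end{lemma}

\begin{proof}
Let $y'$ be a probe with $|y'_a|=1$. Apply (\ref{Probe}) to $B$, with the types $t,t^+(\theta)$ and $d=e_a+e_b$. By (R1),
\[
(x^B_a+x^B_b)(y',t)\le f\big(y',t^+(\theta)\big)+K\eps .
\]
Together with (R2) this shows that, at $(y',t)$, both $1-x^A_a-x^A_b$ and $|x^A_a-x^A_{i(c,\theta)}|$ are at most $\psi(t)-4\eps$. By (R3) the same bound holds for $x^A_{i(c',\theta)}$ at every probe.

Now apply (\ref{Probe}) to $A$, with the types $y$ and $y^\circ+d$. The choices $d=\pm(e_a-e_{i(c,\theta)})$ and $d=e_{i(c',\theta)}$ give (\ref{Pin}). The choice $d=-(e_a+e_b)$ gives
\begin{equation}\label{LowerA}
(x^A_a+x^A_b)(y,t)\ge1-\psi(t).
\end{equation}

Next let $t'=t^-(\theta')$ for an arbitrary $\theta'$. By (\ref{Probe}) for $A$ and (R1),
\[
(x^A_a+x^A_b)(y,t')\le f(y^\circ+e_a+e_b,t')+4\eps .
\]
Hence (R4) yields
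\[
(x^B_a+x^B_b)(y,t')\ge1-f(y,t')-f(y^\circ+e_a+e_b,t')-4\eps .
\]
We have $\|t-t'-e_a-e_b\|_1\le(2L+1)K\eps$. Using (\ref{Probe}) for $B$ and averaging over $\theta'$, we obtain
\begin{equation}\label{LowerB}
(x^B_a+x^B_b)(y,t)\ge1-\phi(y).
\end{equation}
Finally, the supply constraint gives $x^B_b\le1-x^A_b$ and $x^B_a\le1-x^A_a$. With (\ref{LowerA}) and (\ref{LowerB}) these inequalities imply (\ref{Sand}).
\end{proof}

\begin{lemma}\label{Staircase}
For every address $\theta$, with $y^c=y^c(\theta)$ and $t^c=t^c(\theta)$,
\begin{equation}\label{Stair}
1\le\sum_{c=1}^{K-1}\phi(y^c)+360\sum_{c=1}^K\psi(t^c)+(f+z_*)(y^0,t^1)+(f+z_*)(y^K,t^K).
\end{equation}
\end{lemma}

\begin{proof}
Fix $1\le c\le K$ and write $i=i(c,\theta)$, $i'=i(c+1,\theta)$. Then
\[
y^{c-1}-y^c=-d_ce_a+\tau_ie_i-\tau_{i'}e_{i'},
\]
where the term with $i'$ is absent for $c=K$. Apply (\ref{Mon}) to these two types of $A$, with $B$ at $t^c$, and use (\ref{Pin}):
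\[
(\tau_i-d_c)\big(x^A_a(y^c,t^c)-x^A_a(y^{c-1},t^c)\big)\le(2\tau_i+\tau_{i'})\,\psi(t^c).
\]
Since $\tau_i-d_c=d_c/20$ and $2\tau_i+\tau_{i'}\le17\cdot\frac{21}{20}d_c$, it follows that
\begin{equation}\label{StepA}
x^A_a(y^c,t^c)\le x^A_a(y^{c-1},t^c)+357\,\psi(t^c).
\end{equation}
For $c<K$ we have $t^c-t^{c+1}=\eps e_b$, so $x^B_b(y^c,t^{c+1})\le x^B_b(y^c,t^c)$ by (\ref{Mon}). By (\ref{Sand}),
\begin{equation}\label{StepB}
x^A_a(y^c,t^{c+1})\le x^A_a(y^c,t^c)+\phi(y^c)+\psi(t^c).
\end{equation}
At the two ends, (R5), (R6) and (\ref{Pin}) give
\begin{align*}
x^A_a(y^0,t^1)&\le\psi(t^1)+(f+z_*)(y^0,t^1),\\
1&\le x^A_a(y^K,t^K)+\psi(t^K)+(f+z_*)(y^K,t^K).
\end{align*}
Add these two inequalities and all instances of (\ref{StepA}) and (\ref{StepB}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Decoding}]
Let $g_X(\theta)$ be an index $j\in\{0,1\}$ which minimizes $\phi(y^{L+2+j}(\theta))$. Suppose that $X$ is good for $h$. Let $U(\theta)$ be the right side of (\ref{Stair}) without the term $\phi(y^{L+3-h(\theta)}(\theta))$, which belongs to the deleted stone. If $g_X(\theta)\ne h(\theta)$, the omitted term is at most $\phi(y^{L+2+h(\theta)}(\theta))\le U(\theta)$, and hence $U(\theta)\ge1/2$.

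Let $\theta$ be uniform on $\Theta$. The definitions of $\mu_h$ and $\nu$ give the following bounds.
\begin{itemize}
\item Each probe has $\mu_h$-measure at least $\eps^6$.
\item The laws of $y^c(\theta)$ for $c\notin\{L+2,L+3\}$, and of $y^{L+2+h(\theta)}(\theta)$, are at most $\eps^{-3}\mu_h$.
\item The laws of $t^c(\theta)$ and $t^\pm(\theta)$ are at most $\eps^{-6}\nu$.
\item The laws of $(y^0(\theta),t^1(\theta))$ and $(y^K(\theta),t^K(\theta))$ are at most $32K\eps^{-1}\mu_h\otimes\nu$.
\end{itemize}
Inserting the definitions of $\phi$ and $\psi$, we get
\[
2^{-L}\sum_\theta U(\theta)\lesssim\eps+\eps^{-12}\E_hf+\eps^{-1}\E_hz_*\le3\eps .
\]
By Markov's inequality, $U\ge1/2$ holds for at most $2^{L-3}$ addresses.
\end{proof}

\section{Markets with clauses}\label{SecClauses}

It remains to make the rules a consequence of revenue maximization. A \emph{market with clauses} is a market together with a list of clauses, the same at all profiles. We write $V$ for the sum of their deficits. We first add one bidder, with whose help the premises of the rules can be expressed by literals. Then we add bidders whose payments fall whenever a clause is violated. From now on $\E_h$ includes the expectation over the types of added bidders, and $\Rev_h$ denotes the corresponding revenue.

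\subsection{Reading the premises from posted prices}

A \emph{test} compares one coordinate of $y$ or $t$ with a threshold. We use the following tests, and attach a \emph{cost} in $[-1,1]$ to each.
\[
\begin{array}{c|c|c}
\text{coordinate}&\text{thresholds}&\text{corresponding costs}\\ \hline
y_a&0,\ \eps,\ 2\eps,\ 1&-1,\ -\eps,\ \eps,\ 1/2\\
y_i\ \text{(jump item)}&0,\ 1&-1,\ 1/2\\
t_b&(K-c)\eps\quad(1\le c\le K)&(K-2c)\eps-2K\eps^3\\
t_b&1&1/2\\
t_\ell\ \text{(address item)}&2K\eps&K\eps
\end{array}
\]
Number the tests $k=1,\dots,Q$. Test $k$ concerns an item $j_k$, a threshold $\vartheta_k$ and a cost $\gamma_k$. Its \emph{owner} is the bidder whose coordinate is tested. Let $I_k(y,t)$ be $1$ if that coordinate is at least $\vartheta_k$, and $0$ otherwise. Each premise in our list of implications is a conjunction of conditions $I_k=0$ or $I_k=1$.

The costs are chosen so that $\vartheta_k$ is the best posted price for a seller with cost $\gamma_k$. Its profit is $\Pi_k=(\vartheta_k-\gamma_k)\E_hI_k$. The next lemma is a quantitative form of the optimality of posted prices \cite{My81}.

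\begin{lemma}\label{Posted}
Every truthful mechanism for $A$ and $B$ satisfies, for all $h$ and $k$,
\[
\E_h\big[p_A+p_B-\gamma_kz_{j_k}\big]\le\Pi_k-\eps^3\,\E_h|z_{j_k}-I_k|+\sum_{j\ne j_k}\E_hz_j .
\]
\end{lemma}

\begin{proof}
Let $v$ be the tested coordinate and $\Pi(w)=(w-\gamma_k)\PP(v\ge w)$. We first claim that $\Pi_k$ exceeds by at least $\eps^3$ both $0$ and every $\Pi(w)$ with $w\ne\vartheta_k$ in the support of $v$.

If $\vartheta_k$ is the largest value of $v$, then $\Pi_k\ge\eps^2/2$ and all other profits are negative. For a jump item and threshold $0$ we have $\Pi_k=1-\eps$, and the other profits are at most $4\eps$.

For $y_a$, the probability $\PP(v\ge w)$ is $\frac34$, $\frac12$, $\frac14$ up to $O^*(\eps)$ for $w=0$, $w=\eps$, $\eps<w\le2\eps$ respectively, and it is $\eps^2$ for $w=1$. No stone lies in $(\frac95\eps,2\eps)$. Up to factors $1+O^*(\eps)$, the profits of the thresholds $0,\eps,2\eps$ are therefore $\frac34,\eps,\frac14\eps$, and those of their competitors are at most $\frac12,\frac34\eps,\frac15\eps$.

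For $t_b$ and threshold $(K-c)\eps$, a direct computation gives
\[
\Pi\big((K-c')\eps\big)=\Pi_k-\frac{\eps}{2K}(c'-c)^2,\qquad\Pi_k\ge\frac\eps{2K},
\]
while $\Pi(1)\le2\eps^2$ and $\Pi(-1)<0$. This proves the claim.

Now fix all other coordinates of the profile. Let $v^1<\dots<v^q$ be the values of $v$. Let $x^l$ and $u^l$ be the owner's share of $j_k$ and his utility at $v^l$, and put $x^0=0$. By (\ref{Mon}) the increments $\Delta_l=x^l-x^{l-1}$ are nonnegative, and their sum is at most $1$. From $u^1\ge0$ and $u^l\ge u^{l-1}+(v^l-v^{l-1})x^{l-1}$ we get $v^lx^l-u^l\le\sum_{l'\le l}\Delta_{l'}v^{l'}$. If $\Delta$ denotes the increment at $\vartheta_k$, then
\[
\sum_l\PP(v=v^l)\big[(v^l-\gamma_k)x^l-u^l\big]\le\sum_l\Delta_l\Pi(v^l)\le\Pi_k-\eps^3(1-\Delta).
\]
Moreover $|x^l-I_k|\le1-\Delta$ for each $l$.

If the other bidder is eligible for $j_k$, his value for it minus $\gamma_k$ is at most $-1$. So his share $x'$ contributes at most $-x'\le-\eps^3x'$. Finally, his utility is nonnegative, and all values for the remaining items are at most $1$.
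\end{proof}

\begin{proposition}\label{Audit}
There is a market with clauses which has three bidders $A,B,C$, $O^*(1)$ items and clauses, and independent values in $[-2,2]$, such that the following holds. The types of $A$ and $B$ are $\omega^{12}y$ and $\omega^{12}t$. The clauses and the distribution of $C$ do not depend on $h$. Moreover:
\begin{enumerate}
\item For each $h$ there is a deterministic truthful mechanism $M_h$, defined on the support of the corresponding distribution, with $V=0$.
\item Each truthful mechanism $M$ on the union of these supports determines a monotone allocation $X$ on $\mathcal Y\times\mathcal T$ which is good for every $h$ satisfying
\begin{equation}\label{NearOpt}
\Rev_h(M)-\E_hV\ge\Rev_h(M_h)-\omega^{16}.
\end{equation}
\end{enumerate}
\end{proposition}

The type of $C$ selects a \emph{scene}. In scene $k\geq1$ only item $j_k$ may be sold, so a nearly optimal mechanism has to compute $I_k$ there. The incentive constraints of $C$ carry this bit to a much rarer scene $0$, in which the rules apply.

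\begin{proof}
\emph{The market.} Put $\delta=\omega^8$. Bidder $C$ alone is eligible for \emph{scene items} $\mathsf s_0,\dots,\mathsf s_Q$ and \emph{memory items} $\mathsf m_1,\dots,\mathsf m_Q$, and he is eligible for nothing else. His type is given by independent bits $\sigma_0,\dots,\sigma_Q,\xi_1,\dots,\xi_Q$ with
\[
\PP(\sigma_0=1)=\omega^2,\qquad\PP(\sigma_k=1)=\omega,\qquad\PP(\xi_k=1)=\frac\delta{1+\delta}\qquad(k\ge1).
\]
Let $\pi_0=\PP(\sigma=e_0)\in[\omega^2/2,\omega^2]$, and let $\pi\in[\omega/2,\omega]$ be the common value of $\PP(\sigma=e_k)$ for $k\ge1$. The values of $C$ are
\[
\delta(2\sigma_k-1)\ \text{ for }\mathsf s_k,\qquad\xi_k+\delta-\omega^{12}\pi\gamma_k\ \text{ for }\mathsf m_k .
\]

To \emph{impose a clause at} $\sigma'\in\{0,1\}^{Q+1}$ means to put it on the list after adding the literals $z_{\mathsf s_k}$ for $\sigma'_k=0$ and $1-z_{\mathsf s_k}$ for $\sigma'_k=1$. The added literals have sum $\sum_k|z_{\mathsf s_k}-\sigma'_k|$. We impose
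\begin{itemize}
\item at $0$: $z_j=0$ for all basic items $j$;
\item at $e_k$ for $k\ge1$: $z_{j_k}=z_{\mathsf m_k}$, and $z_j=0$ for all basic items $j\ne j_k$;
\item at $e_0$: the conclusion of each implication, enlarged by $z_{\mathsf m_k}$ for each condition $I_k=0$ in its premise and by $1-z_{\mathsf m_k}$ for each condition $I_k=1$.
\end{itemize}
Set $R_1=\delta\big(Q+\E\sum_k\sigma_k\big)+\omega^{12}\pi\sum_k\Pi_k$.

\medskip
\emph{Proof of (1).} Offer $C$ each scene item at the price $\delta$, and $\mathsf m_k$ at the price $1-I_k(y,t)+\delta-\omega^{12}\pi\gamma_k$. He buys $\mathsf m_k$ if and only if $I_k=1$ or $\xi_k=1$. He buys $\mathsf s_k$ if and only if $\sigma_k=1$ and $\xi=0$. These purchases maximize his utility.

If $\xi=0$ and $\sigma=e_k$ with $k\ge1$, sell $j_k$ to the owner of test $k$ at the price $\omega^{12}\vartheta_k$ when $I_k=1$. If $\xi=0$ and $\sigma=e_0$, run the mechanism of Proposition \ref{Reference}, with prices multiplied by $\omega^{12}$. Otherwise $A$ and $B$ receive and pay nothing.

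This mechanism is truthful and has $V=0$. Item $\mathsf m_k$ earns $\delta-\omega^{12}\pi\gamma_k\E_hI_k+O^*(\delta^2)$, and $\PP(\xi\ne0)\lesssim\delta$. Therefore
\begin{equation}\label{RefRevenue}
\Rev_h(M_h)\ge R_1-O^*(\omega^{14}).
\end{equation}

\medskip
\emph{Proof of (2).} Let $X$ be the allocation of $M$ to $A$ and $B$ when $\sigma=e_0$ and $\xi=0$. For fixed $(y,t)$, write $z_j(\sigma)$ and $V(\sigma)$ for the quantities at $\xi=0$, and put
\begin{gather*}
Z_k=\max_\sigma z_{\mathsf m_k}(\sigma),\\
r(\sigma)=V(\sigma)+\sum_{k=0}^Q|z_{\mathsf s_k}(\sigma)-\sigma_k|+\sum_{k=1}^Q\big(Z_k-z_{\mathsf m_k}(\sigma)\big).
\end{gather*}
Let $\bar r$ be the mean of $r(\sigma)$ over $y,t,\sigma$. The clauses imposed at $0$ and at $e_k$ give, for basic items $j$ and $k\geq1$,
\begin{equation}\label{Imposed}
z_j(0)\le r(0),\qquad z_j(e_k)\le r(e_k)\quad(j\ne j_k),\qquad|Z_k-z_{j_k}(e_k)|\le r(e_k).
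\end{equation}

We begin with the payment of $C$. If $\xi=0$, individual rationality bounds it by
\[
\delta\sum_{k=0}^Q\big(\sigma_k-|z_{\mathsf s_k}(\sigma)-\sigma_k|\big)+\sum_{k=1}^Q(\delta-\omega^{12}\pi\gamma_k)z_{\mathsf m_k}(\sigma).
\]
If $\xi=e_k$, he can report $\xi=0$ together with a $\sigma$ which attains $Z_k$. So his utility is at least $Z_k-O^*(\delta)$, and he pays at most $1-Z_k+O^*(\delta)$. This case has probability $P\delta$, where $P=\PP(\xi=0)\ge1/2$. All other $\xi$ contribute at most $O^*(\delta^2)$. Using $\delta\le1$ and the last part of (\ref{Imposed}), we obtain
\begin{multline}\label{BoundC}
\E_h[p_C-V]\le P\Big[\delta\Big(Q+\E\sum_k\sigma_k\Big)-\delta\bar r-\omega^{12}\pi\sum_k\gamma_k\E_hz_{j_k}(e_k)\Big]\\
+O^*(\delta^2+\omega^{12}\bar r).
\end{multline}

Next consider $\omega^{-12}(p_A+p_B)$. By individual rationality it is at most $\sum_jz_j-\eps^{-3}z_*$, where the sum extends over the basic items other than $*$. The profiles with $\xi\ne0$ or $\sum_k\sigma_k\ge2$ thus contribute at most $O^*(\omega^2)$ to its expectation. Among the others, those with $\sigma=0$ contribute at most $O^*(\bar r)$, and those with $\sigma=e_0$ at most $O^*(\omega^2)-P\pi_0\eps^{-3}\E_hz_*(e_0)$. For $\sigma=e_k$, $k\ge1$, we apply Lemma \ref{Posted} and (\ref{Imposed}). Put $H=\sum_{k\geq1}\E_h|z_{j_k}(e_k)-I_k|$. On adding (\ref{BoundC}), the terms containing $\gamma_kz_{j_k}$ cancel, and
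\begin{multline*}
\Rev_h(M)-\E_hV\le R_1-P\Big[\omega^8\bar r+\omega^{12}\pi\eps^3H+\omega^{12}\pi_0\eps^{-3}\E_hz_*(e_0)\Big]\\
+O^*(\omega^{14}+\omega^{12}\bar r).
\end{multline*}
The term $O^*(\omega^{12}\bar r)$ is absorbed by $P\omega^8\bar r$. Hence (\ref{NearOpt}) and (\ref{RefRevenue}) imply
\[
\bar r\lesssim\omega^6,\qquad H\lesssim\omega\eps^{-3}=\eps^{14},\qquad\E_hz_*(e_0)\lesssim\eps^3 .
\]
In particular $\E_hr(e_k)\lesssim\omega^4$ for $0\le k\le Q$.

If the premise of an implication holds at $(y,t)$, the clause imposed at $e_0$ shows that the deficit of its conclusion under $X$ is at most $r(e_0)+\sum_k|z_{\mathsf m_k}(e_0)-I_k|$. By (\ref{Imposed}),
\[
|z_{\mathsf m_k}(e_0)-I_k|\le r(e_0)+r(e_k)+|z_{j_k}(e_k)-I_k| .
\]
Thus $\E_hf\lesssim\omega^4+H\lesssim\eps^{14}$, and $X$ is good for $h$.
\end{proof}

\subsection{Removing the clauses}

An \emph{ordinary} market has nonnegative values, no clauses and no restrictions on eligibility.

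\begin{proposition}\label{Removal}
There is an ordinary market with $O^*(1)$ bidders and items and with independent values in $[0,3]$ which has the following properties. It contains $A,B,C$. Each of their values $v$ in Proposition \ref{Audit} is replaced by $1+\omega^{100}v$, and their other values are $0$. No other distribution depends on $h$. Each truthful mechanism $M'$ for this market determines a truthful mechanism $M$ as in Proposition \ref{Audit} (2), such that (\ref{NearOpt}) holds for every $h$ for which $\Rev_h(M')$ is within $\omega^{117}$ of the optimal revenue.
\end{proposition}

The proof uses additive bidders with two-point values, to whom it is best to sell a prescribed bundle as a whole. The incentive constraints we use for them are those found in Yao's analysis of two-point distributions \cite{Ya17}. Independent values have been used to encode combinatorial problems in work on computational complexity, for instance in \cite{DDT14}.

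\begin{proof}
\emph{The market.} Put $\rho=\omega^{40}$ and $\kappa=\omega^{100}$. Add an item $\hat j$ for each old item $j$, an item $\Gamma$ for each clause $\Gamma$, and an item $(\Gamma,l)$ for each literal $l\in\Gamma$. Add one bidder $r$, called a \emph{packer}, for each of the following bundles $S_r$:
\begin{itemize}
\item for each old item $j$, the bundle $N_j$ consisting of $j$, $\hat j$ and all $(\Gamma,l)$ with $l=z_j$;
\item for each old item $j$, the bundle $N_j'$ consisting of $\hat j$ and all $(\Gamma,l)$ with $l=1-z_j$;
\item for each $(\Gamma,l)$, the bundles $\{\Gamma,(\Gamma,l)\}$ and $\{(\Gamma,l)\}$.
\end{itemize}
Let $k_r=|S_r|$ and $\beta_r=\rho+\rho^2(k_r-1)/2$. Packer $r$ has the value $1+\beta_r+\chi_{rj}$ for $j\in S_r$, and $0$ for other items. The $\chi_{rj}$ are independent bits which equal $1$ with probability $\rho/(1+\rho)$. A configuration $\chi$ with $|\chi|$ ones thus has probability $P_0\rho^{|\chi|}$, where $P_0=\PP(\chi=0)\ge1/2$. Finally add an \emph{outlet}, a bidder with the value $1-\rho^2$ for every item.

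In what follows we count only the shares of a bidder in items for which his value is positive, and write $|x_i|$ for their sum. As before, $z_j$ is the total share of $A,B,C$ in an old item $j$. Let $\bar z_j$ be the part of an item $j$ which goes neither to $A,B,C$ nor to a packer. Put $g_i=p_i-|x_i|$, and let $m$ be the number of items. Individual rationality of the outlet gives
\begin{equation}\label{Accounts}
\sum_ip_i\le m+g_A+g_B+g_C+\sum_rg_r-\rho^2\sum_j\bar z_j ,
\end{equation}
with equality if the outlet buys all that is left at his value. Set
\[
R_0=m+P_0\sum_r\Big[k_r\rho(1+\rho)+3\rho^2\binom{k_r}2\Big]+P_0\rho^2\sum_{r<r'}\ \sum_{j\in S_r,\,j'\in S_{r'}}|\{j,j'\}| .
\]

\medskip
\emph{A lower bound for the optimum.} At each profile in the domain of $M_h$, the items not allocated by $M_h$ can be partitioned into bundles $S_r$. Indeed, take $N_j$ if $z_j=0$ and $N_j'$ if $z_j=1$. For each clause $\Gamma$ take $\{\Gamma,(\Gamma,l)\}$ for one literal $l$ with value $1$, which exists since $V=0$. Cover the remaining items $(\Gamma,l)$ by singletons. Let $b_r\in\{0,1\}$ indicate whether $S_r$ is used.

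If $\chi=0$, serve $A,B,C$ as in $M_h$, replacing each payment $p_i$ by $|x_i|+\kappa p_i$. Otherwise they receive and pay nothing. Packer $r$ is treated as follows.
\begin{itemize}
\item If $\chi_{-r}=0$, he is offered $S_r$ at the price $k_r(1+\beta_r)+1-b_r$. He buys it if $b_r=1$ or $\chi_r\ne0$.
\item If $\chi_{-r}\ne0$, he is offered, at the price $2+\beta_r$ each, the items $j\in S_r$ for which no packer $r'<r$ has $\chi_{r'j}=1$. He buys those with $\chi_{rj}=1$.
\end{itemize}
The outlet buys the rest at his value. This mechanism is truthful on the support. The supply constraint is verified by distinguishing whether no packer, one packer or several packers have $\chi_r\neq0$.

The configurations with $\chi_{-r}=0$ contribute to $P_0^{-1}\E_h g_r$ the amount
\begin{align*}
&k_r\beta_r(1+k_r\rho)+O^*(\rho^3)&&\text{if } b_r=1,\\
&(1+k_r\beta_r)\Big(k_r\rho+\tbinom{k_r}2\rho^2\Big)+O^*(\rho^3)&&\text{if } b_r=0 .
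\end{align*}
Both equal $k_r\rho(1+\rho)+3\rho^2\binom{k_r}2+O^*(\rho^3)$. If the only ones of $\chi$ are at $(r,j)$ and $(r',j')$ with $r\ne r'$, then $g_r+g_{r'}\ge|\{j,j'\}|$. All $g_r$ are nonnegative, and $\bar z=0$ when $\chi=0$. By Lemma \ref{Extension}, rescaled to $[0,3]$, the optimal revenue is therefore at least
\begin{equation}\label{LowerOpt}
R_0+P_0\kappa\Rev_h(M_h)-O^*(\rho^3).
\end{equation}

\medskip
\emph{An upper bound for $M'$.} Let $M$ be the allocation of $M'$ to $A,B,C$ at $\chi=0$, with the payments $g_i/\kappa$. It is truthful. At every profile $g_A+g_B+g_C\lesssim\kappa$, so
\[
\E_h[g_A+g_B+g_C]\le P_0\kappa\Rev_h(M)+O^*(\kappa\rho).
\]

Fix the types of $A,B,C$. For a packer we have $g_r=\beta_r|x_r|+\chi_r\cdot x_r-u_r$. We estimate $\sum_\chi\rho^{|\chi|}g_r$. The configurations with $|\chi|\ge3$, and those with $|\chi_{-r}|=2$ and $\chi_r=0$, contribute at most $O^*(\rho^3)$.

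For fixed $\chi_{-r}$ and $j,j'\in S_r$, let $q_j$ be the share of $r$ in $j$ when $\chi_r=0$, and $q_{jj'}$ his share in $j'$ when $\chi_r=e_j$. Truthfulness gives $u_r(e_j)\ge q_j$ and $u_r(e_j+e_{j'})\ge q_j+q_{jj'}$ for $j\neq j'$. Hence
\begin{align*}
g_r(0)&\le\beta_r\sum_jq_j,\\
g_r(e_j)&\le\beta_r\Big(1+\sum_{j'\ne j}q_{jj'}\Big)+q_{jj}-q_j,\\
g_r(e_j+e_{j'})&\le k_r\beta_r+2-\max\{q_j+q_{jj'},\,q_{j'}+q_{j'j}\}.
\end{align*}
If $|\chi_{-r}|=1$, the first two lines give a contribution of at most $\rho^2\sum_jq_{jj}+O^*(\rho^3)$. We sum this over $r$ and $\chi_{-r}$. A configuration with ones at $(r,j)$ and $(r',j')$, $r\ne r'$, then appears with the coefficient $x_{rj}+x_{r'j'}$, which is at most $|\{j,j'\}|$ by the supply constraint.

If $\chi_{-r}=0$, the choice of $\beta_r$ bounds the contribution by
\[
k_r\rho(1+\rho)+\rho^2\sum_{j<j'}\Big[2+\frac{q_j+q_{j'}}2+q_{jj'}+q_{j'j}-\max\{q_j+q_{jj'},q_{j'}+q_{j'j}\}\Big]+O^*(\rho^3).
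\]
Each bracket is at most $3-|q_j-q_{j'}|/2$. Define, at $\chi=0$,
\[
F=\sum_j\bar z_j+\sum_r\ \sum_{j<j'\text{ in }S_r}|x_{rj}-x_{rj'}| .
\]
Collecting the estimates in (\ref{Accounts}), and using $\kappa\rho\le\rho^3$, we get
\begin{equation}\label{UpperRev}
\Rev_h(M')\le R_0+P_0\Big[\kappa\Rev_h(M)-\tfrac12\rho^2\,\E_hF\Big]+O^*(\rho^3).
\end{equation}

\medskip
\emph{The clauses.} We claim that $V\lesssim F$. The packer of $N_j$ holds the share $1-z_j-\bar z_j$ of item $j$. So all his shares are within $F$ of $1-z_j$. By considering item $\hat j$, we see that all shares of the packer of $N_j'$ are within $2F$ of $z_j$. Thus at most $l+2F$ of item $(\Gamma,l)$ is left for the packer of $\{\Gamma,(\Gamma,l)\}$, and his share of item $\Gamma$ is at most $l+3F$. These shares add up to $1-\bar z_\Gamma$. Hence the deficit of $\Gamma$ is at most $(3|\Gamma|+1)F$, which proves the claim.

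Since $\rho^2/\kappa=\omega^{-20}$, it follows that $\frac12\rho^2F\ge\kappa V$. If $\Rev_h(M')$ is within $\omega^{117}$ of the optimum, then (\ref{LowerOpt}) and (\ref{UpperRev}) yield
\[
\Rev_h(M_h)-\Rev_h(M)+\E_hV\le2\omega^{17}+O^*(\omega^{20})\le\omega^{16}.\qedhere
\]
\end{proof}

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem \ref{OneMarginal}]
Let $D^h$ be the distribution of Proposition \ref{Removal} with all values divided by $3$. Only the value of $A$ for item $a$ depends on $h$. It has $5\cdot2^L+1$ atoms, and every other marginal has at most $K+2$. Distinct values of a coordinate are at least $\omega^{112}\lambda_L/9$ apart. So (1) and (2) hold if $C_0$ is so large that $n,m\le L^{C_0}$ and $L^{-C_0}\le\omega^{118}$.

By Propositions \ref{Removal}, \ref{Audit} and \ref{Decoding}, the output of the learner determines a function $g:\Theta\to\{0,1\}$, in a way which does not involve $h$. If its revenue is at least $\Opt(D^h)-L^{-C_0}$, then $g$ and $h$ differ at no more than $2^{L-3}$ addresses.

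A sample from $D^h$ can be generated by making random choices independent of $h$ and then reading $h$ at no more than one address. Condition on these choices for all samples, on the values read, and on the randomness of the learner. Then $g$ is fixed, and there are $2^{L-1}$ addresses at which the values of $h$ are still independent fair bits. By Hoeffding's inequality, the probability that $g$ is wrong on at most a quarter of them is at most $\exp(-2\cdot2^{L-1}/16)=\exp(-2^L/16)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Put $c_0=1/(3C_0)$. Let $L$ be the largest integer with $2L^{2C_0}\le m$, and let $R=2L^{C_0}$. Form $R$ disjoint blocks of bidders and items, each carrying an independent copy of $D^h$ with the same $h$. All other values are $0$. This defines a product distribution $\widehat D^h$ for $m$ bidders and $m$ items, and $\Opt(\widehat D^h)\ge R\Opt(D^h)$.

Let $M$ be the output of a learner which uses $N\le\exp(m^{c_0})$ samples. Choose a block $r$ uniformly at random, and draw a fresh profile $v$ for the other blocks. Fixing $v$ and restricting $M$ to the bidders and items of block $r$ gives a truthful mechanism $M_{r,v}$. Put $G=\Opt(D^h)-\Rev(M_{r,v},D^h)\ge0$. Bidders outside the blocks pay at most $0$, so
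\[
\Opt(\widehat D^h)-\Rev(M,\widehat D^h)\ge R\,\E_{r,v}G .
\]
The mechanism $M_{r,v}$ is produced from at most $(N+1)R$ samples of $D^h$, and this number is at most $2^{L-1}$ for large $m$. For uniformly random $h$, Theorem \ref{OneMarginal} gives $\PP(G\le L^{-C_0})\le\exp(-2^L/16)$. By Markov's inequality, with probability at least $1-2\exp(-2^L/16)\ge0.99$ over $h$ and $M$ we have $\PP_{r,v}(G\le L^{-C_0})<1/2$. In that case $R\,\E_{r,v}G>1$. Some fixed $h$ therefore has the required property.
\end{proof}

\section{Examples}

The first example shows that a marginal with very many atoms is necessary in Theorem \ref{OneMarginal}.

\begin{example}\label{SmallSupport}
Suppose that each marginal of a product distribution $D$ is supported on at most $s$ points. Let $D'$ be the product of the empirical marginals of $N$ samples. By the Cauchy--Schwarz inequality, the expected total variation distance between $D$ and $D'$ is at most $\frac12nm\sqrt{s/N}$.

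Replacing $p_i(v)$ by $p_i(v)-p_i(0,v_{-i})$ preserves truthfulness, does not lower the revenue, and puts the total payment in $[0,m]$. Let the learner return an optimal mechanism for $D'$, extended by Lemma \ref{Extension} and normalized in this way. Its expected loss under $D$ is at most $nm^2\sqrt{s/N}$. For the family of Theorem \ref{OneMarginal}, $2^LL^{O(1)}$ samples therefore suffice.
\end{example}

The second example shows why Lemma \ref{Sandwich} has to hold at every pair of types. Estimates in the mean alone would not detect the obstruction.

\begin{example}
Take the mechanism of Proposition \ref{Reference} for $h\equiv0$ and extend it to $\mathcal Y\times\mathcal T$ as follows. Bidder $A$ chooses from the same options as before. The prices for $B$ are computed after replacing a reported stone $w_{L+3}(\theta')$ by $w_{L+2}(\theta')$. Then (\ref{IC}) and individual rationality hold exactly.

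Fix $t$ and all coordinates of $y$ other than $y_a$. By (\ref{ChoiceA}), the choice of $A$ is given by a single threshold on $y_a$, or is constant. So it separates $w_{L+2}(\theta')$ from $w_{L+3}(\theta')$ for at most one $\theta'$. Consequently, for every $h$, the supply constraint and all six rules hold outside a set of $\mu_h\otimes\nu$-measure at most $2^{-L}$, and $\E_hz_*\le4\eps^3$. Nevertheless, by Proposition \ref{Decoding}, no monotone allocation is good for both $h\equiv0$ and $h\equiv1$.
\end{example}

\end{document}
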